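\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Var}{Var}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title[Isoperimetric regions in Grassmannians]{Tubes are isoperimetric in Grassmannians of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\sc Abstract.-} We determine the isoperimetric regions of any fixed volume fraction other than $1/2$ in the real, complex and quaternionic Grassmannians $G_k(\F^n)$, when $k$ and $(n-2k)/\sqrt n$ are large. They are the tubes about $G_{k-1}(\F^{n-1})$ and their complements. For half the volume the answer is the same when $k/n$ stays above $(1-3/\sqrt{13})/2$, and is different when $k/n$ stays below this number.}

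\section{Introduction}

Morgan and Ros \cite{MR}, building on White \cite{W} and Grosse-Brauckmann \cite{G}, showed that up to dimension $7$ a strictly stable constant-mean-curvature hypersurface has least area among competitors which enclose the same volume and are close to it in $L^1$. Later work removed the restriction on the dimension \cite{AFM,CES} and treated certain isolated singularities \cite{MN}. The neighborhood in these theorems comes from a compactness argument, so they do not say which stable hypersurface solves the isoperimetric problem. For Grassmannians we obtain a neighborhood whose size is independent of the dimension, and we show that when the rank is large every isoperimetric region lies in such a neighborhood. This leads to the exact solution of the problem.

Let $G_k(\F^n)$ be the space of $k$-planes in $\F^n$, where $\F=\mathbb R$, $\mathbb C$ or $\mathbb H$. By a {\it tube} we mean the set of planes which make at most a given angle with a fixed line. It is a tubular neighborhood of the totally geodesic $G_{k-1}(\F^{n-1})$ of planes containing the line. Fix $\varepsilon>0$ and let $k$ and $(n-2k)/\sqrt n$ be large. Theorem \ref{main} says that the tubes are the only isoperimetric regions with volume fraction in $[\varepsilon,\frac12-k^{-1/2}]$. What happens near half the volume depends on the position of $k/n$ with respect to
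\[
\alpha_*=\tfrac12\big(1-3/\sqrt{13}\big)=0.0839\ldots
\]
If $k/n\geq\alpha_*+\varepsilon$, tubes and their complements are the only solutions on all of $[\varepsilon,1-\varepsilon]$. If $k/n\leq\alpha_*-\varepsilon$, the tube of half the volume is not a solution. For $n=2k$ there is another transition, at the volume fraction $0.1586\ldots$; see Remark \ref{balanced}.

The isoperimetric problem has been solved in few symmetric spaces; see Ros \cite{Ros}. For the projective spaces, which are the case $k=1$, Berger \cite{B} conjectured that the solutions are tubular neighborhoods of projective subspaces. For the real case see Ritor\'e and Ros \cite{RR} and Viana \cite{V}, and for the noncompact spaces of rank one see Kalaj \cite{K}. In higher rank the usual substitute for a solution is the estimate by Ricci curvature of Gromov and Milman \cite{GM}. On large Grassmannians it falls short of the least area by a factor close to $\sqrt2$.

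The proof has three parts. First we show that a region of nearly least area is $L^1$ close to a superlevel set of a first eigenfunction. We use the heat flow of Bakry and Ledoux \cite{BL} and exploit its remainder term, as Carlen and Kerce \cite{CK} and Mossel and Neeman \cite{MoN} did in Gauss space. The missing factor $\sqrt2$ comes from integrating by parts against a parallel tensor, an idea which goes back to Matsushima \cite{Ma}. Second, we compare the areas of all these superlevel sets. Third, we prove the local estimate. It linearizes the area in the manner of Fuglede \cite{F} and, like the Gaussian estimate of Barchiesi, Brancolini and Julin \cite{BBJ}, positions the competitor by its barycenter. No regularity theory is needed.

For sets of finite perimeter we refer to \cite{AFP}, and for the heat semigroup to \cite{BGL}.

\section{The proof}

Let $d=\dim_{\mathbb R}\F$, $k\leq n/2$, $l=n-k$ and $\alpha=k/n$. We regard $M=G_k(\F^n)$ as the set of orthogonal projections $P$ of rank $k$ and put $Q=I-P$. The symbol $\tr$ denotes the real part of the trace, and the metric on $M$ is $dn\tr(XY)$. The volume $\mu$ and the hypersurface measure $\sigma$ are both divided by the total volume of $M$, and $A(\Omega)$ is the corresponding perimeter. Regions are identified up to null sets. We write $\|\cdot\|$ and $\langle\,,\rangle$ for the norm and product of $L^2(\mu)$. A tube is a set $\{|P\e|\geq\text{const}\}$, with $\e\in\F^n$ a unit vector, and $J(v)$ is the perimeter of a tube of volume $v$. Put
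\[
a=\frac2{dn},\qquad b=(1-2\alpha)\sqrt{\frac{a(1+a)}{\alpha(1-\alpha)}},\qquad\delta=\frac1{\sqrt k}.
\]
Then $a\leq\delta^2$, $b\leq2\delta$ and $4a+b^2\geq\delta^2/2$.

Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function, and $\He_j$ the monic Hermite polynomials. We fix $\varepsilon>0$, consider volumes $v\in[\varepsilon,1/2]$, and define $\xi\geq0$ and $\kappa$ by
\[
v=1-\Phi(\xi),\qquad\kappa=\xi b+\delta^2 .
\]
The propositions below concern arbitrary sequences with $k\to\infty$, along which $\F$, $n$, $v$ and all functions and regions may vary. Inequalities are asserted for large $k$, with positive constants $C,c$ that do not vary along the sequence. We pass to subsequences freely.

We recall some standard facts. The space $M$ is an irreducible symmetric space with Ricci curvature $\rho=\frac12+\frac{d-2}{dn}\in[\frac14,\frac34]$. By the Cartan--Helgason theorem (\cite[Ch. V]{H}; see also \cite{JC}), $L^2(M)$ is the sum of invariant spaces $V_m$, indexed by the partitions $m$ with at most $k$ parts, on which $-\Delta$ equals
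\[
\textstyle\sum_i m_i\big(1+a(m_i-1)-ad(i-1)\big).
\]
Those with $\sum m_i\leq j$ span the polynomials of degree at most $j$ in the entries of $P$. Thus $V_1$, $V_{11}$ and $V_2$ have eigenvalues $1$, $2-ad$ and $2+2a$, and every eigenvalue other than $0$ and $1$ is at least $2-2/n$. We denote the projections onto these three spaces by $\Pi$, $\Pi_{11}$ and $\Pi_2$.

Since $\rho\geq1/4$, the heat semigroup $S_t$ is hypercontractive, Lipschitz functions have Gaussian tails, and
\begin{gather}
|\nabla S_tf|\leq S_t|\nabla f|,\qquad|\nabla S_1f|^2\leq S_1(f^2),\label{heat}\\
|\nabla\Phi^{-1}(S_tf)|^2\leq(e^{t/2}-1)^{-1}\quad\text{for }0\leq f\leq1,\label{lip}\\
A(\Omega)\geq\tfrac12\varphi\big(\Phi^{-1}(\mu(\Omega))\big);\label{BL}
\end{gather}
see \cite{BL} and \cite[Chs. 3--5 and 8]{BGL}. All the constants here are independent of the dimension. Every polynomial $g$ below has bounded degree, so by hypercontractivity each fixed $L^j$ norm of $g$ and of $|\nabla g|$ is at most $C\|g\|$.

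The space $V_1$ consists of the functions $u_K=c_0\tr(KP)$ with $K$ Hermitian and traceless. We choose $c_0$ so that $\|u_K\|^2=\tr K^2$, and call the unit sphere $\Sp$. The part of $K$ tangent to $M$ is $PKQ+QKP$, and the second fundamental form of $M$ is $X\mapsto2(Q-P)X^2$. Hence
\begin{equation}\label{grad}
|\nabla u_K|^2=ac_0^2\tr(KPKQ),\qquad\Hess u_K(X,X)=2c_0\tr\big(K(Q-P)X^2\big).
\end{equation}
In particular $f=|P\e|^2$ satisfies $|\nabla f|^2=af(1-f)$, so it has mean $\alpha$ and variance $\tau^2=a\alpha(1-\alpha)/(1+a)$. We call $u_0=(f-\alpha)/\tau\in\Sp$ a {\it tube function}. Its matrix is $K_0=(\e\e^*-I/n)/\sqrt{1-1/n}$, and
\begin{equation}\label{tube}
|\nabla u_0|^2=1+a+bu_0-au_0^2 .
\end{equation}
It follows that $c_0\leq1/\tau$. So for $u,u'\in\Sp$, by \eqref{grad} and the Poincar\'e inequality,
\begin{equation}\label{hess}
|\Hess u|_{\rm op}\leq ac_0\leq C\delta,\qquad\|\nabla u\cdot\nabla u'-\langle u,u'\rangle\|\leq C\delta .
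\end{equation}
Using $\int ug=\int\nabla u\cdot\nabla g$, we see that any fixed number of orthonormal elements of $V_1$ converge, with all their moments, to independent standard Gaussians. Moreover, if $u\perp u'$, then for each $j$
\begin{equation}\label{herm}
\|(\Delta+j)\He_j(u)\|\to0,\qquad\|(\Delta+j+1)(u'\He_j(u))\|\to0 .
\end{equation}

To $u=u_K\in\Sp$ we attach the function $y=u_{K^2-I/n}/\tr K_0^3$ and the numbers
\[
p=\langle y,u\rangle=\frac{\tr K^3}{\tr K_0^3},\qquad q=\|y\|^2=\frac{\tr K^4-1/n}{\tr K_0^4-1/n}.
\]
Note that $q-p^2=\|y-pu\|^2$. At $u=\pm u_0$ we have $y=u_0$, $p=\pm1$ and $q=1$. Our first proposition measures the failure of \eqref{tube} for a general $u$.

\begin{proposition}\label{alg}
For $u\in\Sp$ we have $G:=|\nabla u|^2=\Gamma(u)+R$, where $R=R_1+R_2$ and
\[
\Gamma(t)=1+a+bpt-at^2,\quad R_1=b(y-pu),\quad R_2=(1+\tfrac d2)\,a\,\Pi_{11}(u^2).
\]
Furthermore, with a term $o(1)$ that does not depend on $u$,
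\begin{equation}\label{square}
\Pi(u^2)=\frac{2b\,y}{1+2a},\qquad\|R_2\|^2=(2+d+o(1))\,a^2(1-q).
\end{equation}
If $u$ makes an angle $\theta$ with $\pm u_0$ for some tube function $u_0$, then $\|y-pu\|\leq C\theta$ and $\|R_2\|\leq Ca\theta$. One can choose $\pm u_0$ so that $\theta^2\leq C(1-q)$.
\end{proposition}

\begin{proof}
From $G=(1+\Delta/2)u^2$ and the list of eigenvalues,
\[
G+au^2=1+a+(\tfrac12+a)\Pi(u^2)+R_2 .
\]
The invariant cubic form $\int u_K^3$ is a multiple of $\tr K^3$, so $\Pi(u^2)$ is a fixed multiple of $y$. Comparison with \eqref{tube} determines the multiple and shows that $R_2=0$ at $\pm u_0$. This gives the formula for $G$. Since $y-pu$ and $R_2/a$ are uniformly Lipschitz functions of $u$, it also gives the bounds by $\theta$.

The invariant quartic form $\|R_2\|^2$ is a combination of $\tr K^4$ and $(\tr K^2)^2$, so on $\Sp$ it is a multiple of $1-q$. To find the multiple, let the only nonzero entries of $K$ be $K_{12}=K_{21}=1/\sqrt2$. Then $q\to1/2$. By \eqref{grad}, up to an affine function of $P$,
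\[
G+au^2=ac_0^2\big(|P_{12}|^2-(P_{11}-\alpha)(P_{22}-\alpha)\big)
=a\Big(\tfrac12\sum_{i=1}^dx_i^2-x_{d+1}x_{d+2}\Big),
\]
where the $x_i\in V_1$ are asymptotically orthonormal. The last bracket has variance $1+d/2+o(1)$. Its component in $V_1$ is $O(b)$, by polarizing the formula for $\Pi(u^2)$. This proves \eqref{square}.

Finally, after a change of sign, let $\e$ be an eigenvector of $K$ whose eigenvalue is positive and of greatest modulus. Then $K=\cos\theta\,K_0+\sin\theta\,K'$, where $\theta<\pi/2$ and $K'$ is a traceless unit matrix on $\e^\perp$ with $\sin\theta\,|K'|_{\rm op}\leq(1+C/n)\cos\theta$. On $\e^\perp$ the matrix $K_0$ is a scalar of size $O(1/n)$. Therefore
\[
\tr K^4\leq\cos^4\theta\,\tr K_0^4+\sin^2\theta\,(\cos^2\theta+C/n).
\]
As $\tr K_0^4=1+O(1/n)$, we get $1-q\geq\frac12\sin^2\theta$.
\end{proof}

The next result is the global part of the argument.

\begin{proposition}\label{global}
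If $\mu(\Omega)=v$ and $A(\Omega)\leq\varphi(\xi)+o(1)$, then $\|\Pi\chi_\Omega\|=\varphi(\xi)+o(1)$.
\end{proposition}

\begin{proof}
We start with a divergence identity. At a diagonal $P$, let $E_i$ be the Hermitian off-diagonal matrices whose upper right $k\times l$ block has a single nonzero entry, equal to a standard unit of $\F$ divided by $\sqrt2$. Rescale the identification of tangent vectors with matrices so that the $E_i$ are an orthonormal basis. Consider the symmetric tensors $T_B(X,Y)=\tr(BXY)$, for Hermitian $B$ commuting with $P$. By \eqref{grad} they include $\Hess u$ for $u\in V_1$. Let $\pi$ be the orthogonal projection onto the space of these tensors.

If $B=PBP$, then $|T_B|^2=\frac{dl}4\tr B^2$, and if $B=QBQ$, then $|T_B|^2=\frac{dk}4\tr B^2$. Both families contain the metric, and their traceless parts are orthogonal. Hence $(\pi T)_{ij}=\sum\beta_{ijrs}T_{rs}$, where
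\[
\beta_{ijrs}=\frac4d\tr\Big(\Big(\frac Pl+\frac Qk\Big)E_iE_jE_rE_s\Big)-\frac{\delta_{ij}\delta_{rs}}{dkl}.
\]
The tensor $\beta$ is invariant, hence parallel. It satisfies
\begin{equation}\label{beta}
|\pi T|_{\rm op}\leq C\delta|T|,\qquad\Big|\sum\beta_{ijrs}T_{ir}T'_{js}\Big|\leq C\delta^2|T||T'| ,
\end{equation}
where $T'$ need not be symmetric. The first bound holds because $|\pi(X\otimes X)|^2\leq C/k$ for unit $X$. For the second, note that for given $(i,r)$ the traces of $PE_iE_jE_rE_s$ and $QE_iE_jE_rE_s$ each vanish for all but at most $d^2$ pairs $(j,s)$, and conversely.

For a smooth function $h$ put $Z=\nabla h$, $T=\Hess h$ and
\[
Y_i=\sum(\beta_{ijrs}-\beta_{sjri})Z_jT_{rs}.
\]
By \eqref{beta}, $|Y|\leq C\delta|Z||T|$. The coefficient is skew in $(i,s)$, so the third derivatives in $\Div Y$ reduce to a curvature term. This term is an invariant quadratic form in $Z$, hence a constant times $|Z|^2$. We find the constant by integrating $\Div Y$ for $h\in\Sp$, where $\pi T=T$ and $\int|T|^2=1-\rho$ by Bochner's formula. The result is
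\begin{equation}\label{div}
\Div Y=|\pi T|^2-(1-\rho)|Z|^2+O(\delta^2)(|T|^2+|Z|^2).
\end{equation}

Now let $f=S_t\chi_\Omega$ and $h=\Phi^{-1}(f)$, so that $\partial_th=\Delta h-h|Z|^2$. Put $W=\sqrt{1+|Z|^2}$, $\omega=\varphi(h)/W$ and $\mathcal B(t)=\int\varphi(h)W$. We have
\begin{align*}
(\Delta-\partial_t)\varphi(h)&=-\varphi(h)|Z|^2,\\
W(\Delta-\partial_t)W&=|T|^2-|TZ|^2/W^2+\rho|Z|^2+|Z|^4+2hT(Z,Z),
\end{align*}
and so, as in \cite{BL},
\begin{equation}\label{bobkov}
-\mathcal B'=\int\omega\Big(|T|^2-\frac{|TZ|^2}{W^2}-(1-\rho)|Z|^2\Big).
\end{equation}
Here $\mathcal B(\infty)=\varphi(\xi)$, $\limsup_{t\to0}\mathcal B\leq A(\Omega)$ and $\mathcal B'\leq\int|\nabla f|\leq A(\Omega)$. Thus $\mathcal B(t_0)-\mathcal B(\infty)\leq t_0+o(1)$ for each fixed $t_0>0$.

For $t\geq t_0$, \eqref{lip} shows that $|Z|$ is bounded and decays exponentially. Then \eqref{bobkov} gives $\int_{t_0}^\infty\!\int\omega|T|^2\leq C(t_0)$. Also $|\nabla\omega|\leq\omega(|h||Z|+|T|)$, so
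\[
|\nabla\omega\cdot Y|\leq C(t_0)\,\delta\,(\omega|T|^2+|Z|^2).
\]
Multiply \eqref{div} by $\omega$ and integrate over $M\times(t_0,\infty)$. We find that $(1-\rho)|Z|^2$ may be replaced by $|\pi T|^2$ in the time integral of \eqref{bobkov}, with error $o(1)$. By \eqref{beta}, $|TZ|^2\leq|Z|^2(|T-\pi T|^2+C\delta|T|^2)$. Therefore
\[
\int_{t_0}^\infty\!\!\int\frac{\omega}{W^2}\,|T-\pi T|^2\leq t_0+o(1).
\]
Since $t_0$ is arbitrary, for any fixed $t_1\geq2$ there are times $t\in[t_1,t_1+1]$ at which $\int\varphi(h)|T-\pi T|^2\to0$.

We remove the weight $\varphi(h)$. Let $X_j$ be an orthonormal basis of Killing fields, normalized so that $\sum(X_jg)^2=|\nabla g|^2$. They commute with $S_t$. At a given point the basis can be chosen so that those which do not vanish there are orthonormal and have zero covariant derivative. So by \eqref{heat} and \eqref{lip},
\[
|\Hess f|^2\leq\textstyle\sum|\nabla X_jf|^2\leq S_1|\nabla S_{t-1}\chi_\Omega|^2\leq C.
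\]
If $t_1$ is large, $h$ has a small Lipschitz constant. Since $\int\Phi(h)=v$, Gaussian concentration then bounds $T=\Hess f/\varphi(h)+hZ\otimes Z$ in $L^4$. Hence $\int|T-\pi T|^2\to0$. By \eqref{div} and Bochner's formula this means that $\int(\Delta h)^2-|\nabla h|^2\to0$. The gap in the spectrum now gives $\|h-c_1-c_2u\|\to0$ for some $u\in\Sp$ and constants $c_1$ and $c_2\geq0$.

We may assume that $t$ and $v$ converge, and we keep these letters for the limits. Let $a_j$ be the coefficients of $\chi_{[\xi,\infty)}$ in the orthonormal Hermite basis, so that $\sum a_j^2=v$ and $a_1=\varphi(\xi)$. The function $\Phi(c_1+c_2x)$ has Gaussian mean $v$. By Mehler's formula its coefficients are $\gamma^ja_j$, with $\gamma=c_2/\sqrt{1+c_2^2}$. By \eqref{herm}, the spectral measure of $f$ for $-\Delta$ converges to the measure with mass $\gamma^{2j}a_j^2$ at each integer $j\geq0$.

The spectral measures of $\chi_\Omega$ are tight, because $\langle\chi_\Omega-S_s\chi_\Omega,\chi_\Omega\rangle\leq C\sqrt s\,A(\Omega)$ by \eqref{lip}. So their limit has total mass $v$, and it consists of the masses $(\gamma e^t)^{2j}a_j^2$. This forces $\gamma e^t=1$. As $1$ is the only eigenvalue in $(0,3/2)$, we conclude that $\|\Pi\chi_\Omega\|^2\to a_1^2$.
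\end{proof}

We turn to the regions $\Omega_u=\{u\geq z\}$, where $u\in\Sp$ and $z$ is chosen so that $\mu(\Omega_u)=v$. Their boundaries may be singular, but only in a set of very small measure, which we now cut away. Suppose that $u$ makes an angle at most $\theta\leq\pi$ with some $\pm u_0$. Call a quantity {\it negligible}, and denote it by $\nn$, if it is $O((\theta\delta)^j)$ for every $j$. In particular $\nn=0$ when $\theta=0$. Since $\|R\|\leq C\theta\delta$, the set $\{|R|\geq\sqrt\delta\}$ has negligible volume.

Fix a large $L$ and work in the band $|u|\leq L$. Where $|R|\leq7\sqrt\delta$ we have $G=1+o(1)$ and, by \eqref{hess}, $|\nabla R|\leq C\delta$. Put $\Sigma_j=\{u=z,\ |R|<j\sqrt\delta\}$. The flow lines of $\nabla u/G$ through $\Sigma_6$ cross the whole band, and $R$ changes along them by $O(\delta)$. They give coordinates $(x,t)\in\Sigma_6\times[-L,L]$, with $t=u$. The part of the band which does not lie over $\Sigma_2$ is negligible. The two factors are orthogonal. By \eqref{hess} and $\Div(\nabla u/G)=-u+o(1)$,
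\begin{equation}\label{coord}
ds^2=(1+o(1))(dx^2+dt^2),\qquad d\mu=(1+o(1))\frac{\varphi(t)}{\varphi(z)}\,d\sigma(x)\,dt.
\end{equation}
Integration along the flow lines gives, for polynomials $g$,
\begin{equation}\label{trace}
\int_{\Sigma_6}\sup_{|t-z|\leq1}g(x,t)^2\,d\sigma\leq C\|g\|^2,\qquad\int_{\Sigma_6\setminus\Sigma_2}g^2\,d\sigma\leq\nn\|g\|^2 .
\end{equation}
Let $\zeta$ be a fixed smooth function of $R/\sqrt\delta$ with values in $[0,1]$, equal to $1$ for $|R|\leq4\sqrt\delta$ and to $0$ for $|R|\geq5\sqrt\delta$. Define
\[
A_*(u)=\int_{u=z}\zeta\,d\sigma .
\]

If $g$ is a polynomial of bounded norm with $\langle g,\He_j(u)\rangle\to0$ for all $j\geq2$, then
\begin{equation}\label{level}
\int_{u=z}\zeta g\,d\sigma=\varphi(z)\big(\langle g,1\rangle+z\langle g,u\rangle\big)+o(1).
\end{equation}
Indeed, the images of $g\mu$ under $u$ subconverge, with their moments, to a measure with a square integrable density with respect to the Gaussian. By hypothesis this density is affine. By \eqref{coord}, $\int_{u=t}\zeta g\,d\sigma$ differs from its value at $z$ by at most $C|t-z|^{1/2}+o(1)$, and \eqref{level} follows by averaging over a short interval. In particular $J(v)=\varphi(\xi)+o(1)$.

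We locate $z$ by Stein's method \cite{S}. Let $f$ be the bounded Lipschitz solution of $f'-tf=\chi_{[z,\infty)}-1+\Phi(z)$. Since $\int uf(u)=\int Gf'(u)$,
\[
\Phi(z)-\Phi(\xi)=\int(1-G)f'(u)=-bp\int uf'(u)-\int R_1f'(u)+O(a).
\]
The last integral is $o(\delta)$, because $R_1\in V_1$ is orthogonal to $u$. The Hermite expansion of $f$ gives $\int tf'\varphi\,dt=-(z^2-1)\varphi(z)/3$. Hence
\begin{equation}\label{z}
z=\xi+\tfrac13bp(\xi^2-1)+o(\delta).
\end{equation}

Finally, let $\nu=\nabla u/|\nabla u|$, $m(t)=t+\Gamma'(t)/2$ and $H=m/\sqrt\Gamma$. In our coordinates the mean curvature of the level sets is
\begin{equation}\label{mean}
\begin{gathered}
-\Div\nu=\frac{m(u)}{\sqrt G}+\frac{\nabla u\cdot\nabla R}{2G^{3/2}}=H(u)+r,\\
r=-(\tfrac12+o(1))\,m(u)R+(\tfrac12+o(1))\,\nabla u\cdot\nabla R .
\end{gathered}
\end{equation}
Here $H'=1+o(1)$ and, by \eqref{z},
\begin{equation}\label{m}
m(z)=\xi+bp/6+O(\xi\delta)+o(\delta).
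\end{equation}
Since $R_1\perp u$, we have in $L^2$
\begin{equation}\label{R1}
\nabla u\cdot\nabla R_1=(1+\Delta/2)(uR_1)=\tfrac12\Pi(uR_1)+O(ab\theta),
\end{equation}
and $\|\Pi(uR_1)\|\leq Cb^2\theta$ by \eqref{square}. Consequently
\begin{equation}\label{r}
\|m(z)R\|+\|\nabla u\cdot\nabla R\|\leq C\kappa\theta .
\end{equation}

We can now compare the regions $\Omega_u$ with the tubes. Define
\[
F(p,q)=\frac{\xi b}6(1-p)+\frac{7b^2}{72}(q-p^2)+\Big(\frac a4(1-\xi^2)-\frac{b^2}{36}\Big)(1-q).
\]

\begin{proposition}\label{area}
If $u\in\Sp$ makes an angle $\theta$ with a tube function $u_0$, then
\[
A_*(u)=J(v)+\varphi(\xi)F(p,q)+o(\kappa\theta^2).
\]
If it makes an angle $\theta$ with $-u_0$, then
\[
A_*(u)=J(1-v)+\varphi(\xi)\big(F(p,q)-F(-1,1)\big)+o(\kappa\theta^2).
\]
\end{proposition}

\begin{proof}
Assume $\theta>0$ and move from $\pm u_0$ to the given function along a great circle, with unit speed. Let $z$ vary so that $\int_{u\geq z}\zeta\,d\mu$ keeps its final value $v+\nn$. All the formulas above remain valid along the path. At the start $\zeta=1$, and the region is a tube or the complement of one. Since $J'$ is the mean curvature, which is bounded, the initial area is $J(v)+\nn$ or $J(1-v)+\nn$.

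The outward velocity of the level set is $V=(\dot u-\dot z)/|\nabla u|$. Terms containing derivatives of $\zeta$ are negligible by \eqref{trace}. The constraint gives $\int_{u=z}\zeta V\,d\sigma=\nn$, so $\dot z=o(1)$ by \eqref{level}. By the first variation formula, \eqref{mean} and \eqref{r},
\[
\dot A_*=\int_{u=z}\zeta rV\,d\sigma+\nn=\frac12\int_{u=z}\zeta\big(\nabla u\cdot\nabla R-m(z)R\big)\dot u\,d\sigma+o(\kappa\theta).
\]
Apply \eqref{level} to the four polynomials
\[
\frac{R_1\dot u}{b\theta},\qquad\frac{(\nabla u\cdot\nabla R_1)\dot u}{b\delta\theta},\qquad\frac{R_2\dot u}{a\theta},\qquad\frac{(\nabla u\cdot\nabla R_2)\dot u}{a\theta},
\]
omitting the first two if $b=0$. By \eqref{herm} and \eqref{R1}, the first two are asymptotically orthogonal to $\He_j(u)$ for $j\neq0$, and the third for $j\neq1$. For the fourth, an integration by parts and \eqref{hess} give
\[
\int(\nabla u\cdot\nabla R_2)\,\dot u\He_j(u)=\int R_2\,\dot u\He_{j+1}(u)+o(a\theta),
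\]
so only $j=0$ contributes. Therefore
\[
\frac{2\dot A_*}{\varphi(\xi)}=-m(z)\langle R_1,\dot u\rangle+\frac12\langle R_1,u\dot u\rangle+(1-\xi^2)\langle R_2,u\dot u\rangle+o(\kappa\theta).
\]

From the definitions, $\langle y,\dot u\rangle=\dot p/3$, $\langle\dot y,u\rangle=2\dot p/3$ and $\langle\dot y,y\rangle=\dot q/2$. Differentiating \eqref{square} we obtain
\begin{gather*}
\langle R_1,\dot u\rangle=\frac{b\dot p}3,\qquad\langle R_1,u\dot u\rangle=\frac{b^2}{1+2a}\Big(\frac{\dot q}2-\frac{2p\dot p}3\Big),\\
\langle R_2,u\dot u\rangle=\frac{\langle R_2,\dot R_2\rangle}{(2+d)a}=-\big(\tfrac12+o(1)\big)a\dot q .
\end{gather*}
These are $O(b\theta)$, $O(b^2\theta)$ and $O(a\theta)$ respectively. With \eqref{m} we get
\[
\frac{\dot A_*}{\varphi(\xi)}=-\frac{\xi b}6\dot p-\frac{7b^2}{36}p\dot p+\Big(\frac{b^2}8-\frac a4(1-\xi^2)\Big)\dot q+o(\kappa\theta)=\dot F+o(\kappa\theta).
\]
Now integrate along the path.
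\end{proof}

The following is our counterpart of the theorem of \cite{MR}. What matters is that $\int|w|$ may tend to zero arbitrarily slowly as the dimension grows.

\begin{proposition}\label{local}
Let $u\in\Sp$ make an angle $\theta$ with some $\pm u_0$. Let $\mu(\Omega)=v$ and $w=\chi_\Omega-\chi_{\Omega_u}$. Suppose that
\[
\int|w|\to0\qquad\text{and}\qquad\|\Pi w\|\leq2\int|w||u-z|.
\]
Then $A(\Omega)\geq A_*(u)-C\kappa^2\theta^2$. If $\theta=0$, then $A(\Omega)>A_*(u)$ unless $\Omega=\Omega_u$.
\end{proposition}

\begin{proof}
Fix a small $\eta>0$, and take $L$ so large that $\{|t|\geq L-1\}$ has Gaussian measure at most $\eta^2$. Until $\eta$ is chosen, $C$ will not depend on $\eta$ or $L$, although the terms $o(\cdot)$ and $\nn$ may. Let $X$ be $\zeta\nu$ times a cutoff function of $u$ which equals $1$ for $|u-z|\leq1$ and $0$ for $|u-z|\geq2$. Then $X$ is smooth, $|X|\leq1$ and $|\Div X|\leq C$. Write $\chi=\chi_\Omega$ and
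\[
\E=\int|D\chi|-X\cdot D\chi,\qquad U=\int_{|u-z|<\eta}|w||u-z|,\qquad U'=\int_{|u-z|\geq\eta}|w|.
\]
Since $\int w=0$, the divergence theorem gives
\[
A(\Omega)=A_*(u)+\E+\int w\,\big(-\Div X-H(z)\big).
\]
Let $\mathcal I=(z-\eta,z+\eta)$. On each flow line,
\begin{equation}\label{line}
\Big(\int_{\mathcal I}|w|\,dt\Big)^2\leq4\int_{\mathcal I}|w||t-z|\,dt .
\end{equation}
On $\Sigma_3\times\mathcal I$ we have $X=\nu$ and $m(u)R=m(z)R+o(1)|u-z|$. So \eqref{mean}, \eqref{trace}, \eqref{r}, \eqref{line} and the Schwarz inequality yield
\begin{equation}\label{basic}
A(\Omega)\geq A_*(u)+\E-(1+o(1))U-C\kappa\theta\sqrt U-CU'-\nn .
\end{equation}
It remains to bound $U'$ and $U$ by $\E$.

By the coarea formula there is $t\in(z+\eta/2,z+\eta)$ such that $\sigma(\{u=t\}\setminus\Omega)\leq C\eta^{-2}U+\nn$. Apply the divergence theorem to $X$ on $E=\{u>t\}\setminus\Omega$. It gives
\[
A(E)\leq\E+C\mu(E)+2\sigma(\{u=t\}\setminus\Omega).
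\]
Since $\mu(E)\to0$, \eqref{BL} gives $\mu(E)=o(A(E))$. The same argument applies below the level $z$. Hence
\begin{equation}\label{far}
U'\leq o(\E+U)+\nn .
\end{equation}

To bound $U$, consider the $BV$ function $f(x)=\int_{\mathcal I}w(x,t)\,dt$ on $\Sigma_3$. It satisfies $|f|\leq\eta$. Let
\[
\E_0=\int_{\Sigma_3\times\mathcal I}|D\chi|-D_t\chi
\]
be computed in the product metric. Multiplying $s_1$ by $1+o(1)$ changes $\sqrt{s_1^2+s_2^2}-s_2$ only by a factor $1+o(1)$, so \eqref{coord} gives $\E_0\leq(1+C\eta)\E$. Let $Y$ be a continuous vector field with compact support on $\Sigma_3$ and $|Y|\leq1$. Then $Y+\sqrt{1-|Y|^2}\,\partial_t$ is a unit vector, and $D_t\chi$ has total at most $1$ on each line. Thus
\begin{equation}\label{dual}
\int Y\cdot Df\leq\E_0+\int\big(1-\sqrt{1-|Y|^2}\big)\,d\sigma .
\end{equation}

Let $\zeta_1$ be a cutoff like $\zeta$, equal to $1$ on $\Sigma_2$ and compactly supported in $\Sigma_3$, and put $\mathcal N=\int(\zeta_1f)^2d\sigma$. By \eqref{line}, $\mathcal N\leq CU$. The lines on which $\chi$ fails to be nondecreasing in $\mathcal I$ have measure at most $\E_0/2$, and on them $\int_{\mathcal I}|w||t-z|\,dt\leq\eta^2$. On the other lines this integral equals $f^2/2$. Hence
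\begin{equation}\label{U}
U\leq\tfrac12\mathcal N+C\eta(\E+U)+\nn .
\end{equation}

We extend $f$ to $M$ in order to use the spectrum. Let $\psi(t)$ be an even cutoff with support in $(-L,L)$, equal to $1$ for $|t|\leq L-1$, with $|\psi'|\leq2$. Put $\tilde f=\psi(t)\zeta_1(x)f(x)$, extended by zero. By \eqref{coord}, $\varphi(z)\|\tilde f\|^2=(1+O(\eta))\mathcal N$. We claim that
\begin{equation}\label{orth}
|\langle\tilde f,1\rangle|+\|\Pi\tilde f\|\leq C\eta\sqrt{\E+U}+\nn .
\end{equation}
First, $\langle\tilde f,u\rangle=o(\sqrt{\mathcal N})$ because $\psi$ is even. Next let $g$ be $1$ or an element of $\Sp$ orthogonal to $u$. By \eqref{hess}, $\sup_t|g(x,t)-g(x,z)|$ tends to zero in $L^2(\Sigma_3)$. So by \eqref{coord}, \eqref{trace} and \eqref{line}, both $\varphi(z)\langle\tilde f,g\rangle$ and $\int_{|u-z|<\eta}wg$ differ from $\int\zeta_1fg\,d\sigma$ by at most $C\eta\sqrt U+\nn$. By the hypothesis on $\Pi w$ and H\"older's inequality,
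\[
\Big|\int_{|u-z|<\eta}wg\Big|\leq2U+CU'^{\,3/4}=o\big(\sqrt{U+U'}\big).
\]
With \eqref{far}, this proves \eqref{orth}.

Let $Z=\int_0^\infty\nabla S_t\tilde f\,dt$. This field is continuous, $|Z|\leq C\eta$ by \eqref{lip}, and $\Var\tilde f=\int Z\cdot D\tilde f$. Since the eigenvalues above $1$ are at least $2-2/n$,
\[
\|Z\|^2\leq(\tfrac12+o(1))\|\tilde f\|^2+\|\Pi\tilde f\|^2 .
\]
In $D\tilde f=\psi\zeta_1Df+f\nabla(\psi\zeta_1)$, the second term has $L^2$ norm at most $C\eta\sqrt{\mathcal N}+\nn$. The first term contributes $\int Y\cdot Df$ to $\varphi(z)\Var\tilde f$. Here $Y(x)$ is the integral over $t$ of the $\Sigma_3$ component of $\psi\zeta_1Z$, against the weight $(1+o(1))\varphi(t)$ of \eqref{coord}. By Jensen's inequality, $|Y|\leq C\eta$ and $\int|Y|^2d\sigma\leq(1+o(1))\varphi(z)\|Z\|^2$. Now \eqref{dual} and \eqref{orth} give
\[
\mathcal N\leq\E+\tfrac14\mathcal N+C\eta(\E+U)+\nn .
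\]
With \eqref{U} this becomes $U\leq\frac23\E+C\eta(\E+U)+\nn$. Choose $\eta$ so small that $U\leq\frac34\E+\nn$. Then \eqref{basic} and \eqref{far} yield
\[
A(\Omega)\geq A_*(u)+\tfrac18\E-C\kappa^2\theta^2 .
\]
If $\theta=0$ and $A(\Omega)\leq A_*(u)$, then $\E=0$ and $\nn=0$. Hence $U=U'=0$, and so $w=0$.
\end{proof}

The main theorem follows by combining the four propositions.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is $N$ with the following property. Let $\F=\mathbb R$, $\mathbb C$ or $\mathbb H$, let $k\geq N$ and $n-2k\geq N\sqrt n$, and let $v$ denote volume fraction in $G_k(\F^n)$.
\begin{enumerate}
\item[(i)] For $\varepsilon\leq v\leq\frac12-k^{-1/2}$, the isoperimetric regions are exactly the tubes.
\item[(ii)] If $k/n\geq\alpha_*+\varepsilon$, the same holds for $\varepsilon\leq v<\frac12$, and for $v=\frac12$ they are exactly the tubes and their complements.
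\item[(iii)] If $k/n\leq\alpha_*-\varepsilon$, the tubes with $v=\frac12$ are not isoperimetric.
\end{enumerate}
\end{theorem}

The solutions for the volume fraction $1-v$ are the complements of those for $v$. In (i) and (ii) they are the tubular neighborhoods of $G_k(\F^{n-1})$.

\begin{proof}
It suffices to prove the assertions for the late terms of a sequence with $N\to\infty$. Put
\[
\Lambda=\frac{\xi b}{12}+\frac a4(1-\xi^2)-\frac{b^2}{36}.
\]
Since $p^2\leq q\leq1$, we have $1-p\geq(1-q)/2$, and hence $F(p,q)\geq\Lambda(1-q)$. We check that in cases (i) and (ii)
\begin{equation}\label{Lambda}
\Lambda\geq c\kappa .
\end{equation}
The hypothesis on $n-2k$ gives $b\geq Na$, so $\Lambda\geq\xi b/24+a/4-b^2/36$. In case (i), $\xi\geq\sqrt{2\pi}\,\delta\geq b$. In case (ii), $b^2\leq(9-c)a$, because $(1-2\alpha)^2/(\alpha(1-\alpha))$ decreases on $(0,\frac12]$ and equals $9$ at $\alpha_*$. In both cases $\Lambda\geq c(\xi b+a+b^2)$, which gives \eqref{Lambda}.

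We also need that $J(1-v)>J(v)$ for $v<1/2$. Write $|P\e|=\sin s$, so that $s$ is proportional to a distance function. The level sets of $s$ have area proportional to $j(s)=\sin^{m_1}\!s\,\cos^{m_2}\!s$, where $m_1=dk-1<m_2=dl-1$. The function $\lambda=j'/j$ satisfies
\[
-\lambda'=m_1+m_2+\frac{(\sqrt{\lambda^2+4m_1m_2}+\lambda)^2}{4m_1}+\frac{(\sqrt{\lambda^2+4m_1m_2}-\lambda)^2}{4m_2}.
\]
For given $|\lambda|>0$ this is larger on the left of the maximum of $j$ than on the right. Since $d(\log j)=\lambda\,d\lambda/\lambda'$, it follows that for given $j$ the value of $|\lambda|$ is larger on the left. So the right tail, which is a tube, has more volume $\int dj/|\lambda|$ than the left tail with the same boundary area. In particular $J$ increases up to a volume greater than $1/2$, and the claim follows.

Now let $\Omega$ be an isoperimetric region of volume $v$, in case (i) or (ii). Such regions exist because $M$ is compact. We have $A(\Omega)\leq J(v)=\varphi(\xi)+o(1)$, so Proposition \ref{global} applies. The map $u\mapsto\Pi\chi_{\Omega_u}/\|\Pi\chi_{\Omega_u}\|$ of $\Sp$ to itself is continuous, and its value at $u$ has positive product with $u$. It is therefore homotopic to the identity, and onto. Choose $u$ so that $\Pi\chi_{\Omega_u}$ is a positive multiple of $\Pi\chi_\Omega$.

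By the Gaussian limit, $\Pi\chi_{\Omega_u}=\varphi(\xi)u+o(1)$. Hence $w=\chi_\Omega-\chi_{\Omega_u}$ satisfies
\[
\int|w||u-z|=-\langle w,u\rangle\to0,
\]
and so $\int|w|\to0$. Also $\Pi w$ is parallel to $\Pi\chi_{\Omega_u}$, so $\|\Pi w\|\leq2|\langle w,u\rangle|$. Thus Proposition \ref{local} applies.

First use Propositions \ref{area} and \ref{local} with an arbitrary tube function. Since $A(\Omega)\leq J(v)$ and $\kappa\to0$, they give $F(p,q)\leq o(\kappa)$. By \eqref{Lambda}, $q\to1$. Now use them again with the $\pm u_0$ of Proposition \ref{alg}, for which $\theta^2\leq C(1-q)$. If the sign is $+$,
\[
0\geq A(\Omega)-J(v)\geq\varphi(\xi)\Lambda(1-q)-o(\kappa\theta^2)\geq c\kappa\theta^2 .
\]
If the sign is $-$, then $p\to-1$, and $F(p,q)\leq o(\kappa)$ forces $\xi b=o(\kappa)$. Moreover $1+p\leq1-p^2=1-q+\|y-pu\|^2\leq C(1-q)$. Hence
\[
F(p,q)-F(-1,1)\geq\Big(\Lambda-\frac{\xi b}{12}\Big)(1-q)-\frac{\xi b}6(1+p)\geq c\kappa(1-q),
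\]
and so $0\geq A(\Omega)-J(1-v)\geq c\kappa\theta^2$.

In both cases $\theta=0$. Then $A_*(u)\geq J(v)\geq A(\Omega)$, and $\Omega=\Omega_u$ by Proposition \ref{local}. With the sign $+$, $\Omega$ is a tube. With the sign $-$, it is the complement of a tube and $J(1-v)\leq J(v)$, so $v=1/2$. All tubes of a given volume are congruent, so (i) and (ii) are proved.

For (iii), take a matrix $K$ whose eigenvalues are $O(n^{-1/2})$. Then $p,q\to0$, and since $\xi=0$ and $b^2\geq(9+c)a$,
\[
F(p,q)=\frac a4-\frac{b^2}{36}+o(\delta^2)\leq-c\delta^2 .
\]
By Proposition \ref{area}, $A_*(u)\leq J(v)-c\delta^2$. By the coarea formula there is a level $t$ within $\delta^3$ of $z$ whose intersection with $\{|R|\geq\sqrt\delta\}$ has area at most $\delta^3$. The mean curvature \eqref{mean} is bounded where $\zeta\neq0$, so $\{u\geq t\}$ has volume $v+O(\delta^3)$ and perimeter at most $A_*(u)+O(\delta^3)$. The isoperimetric profile of a closed manifold with nonnegative Ricci curvature is concave \cite[Thm. 1.8]{Mi}. Ours is at most $1$ at the volume $1/2$, so it is uniformly Lipschitz near $v$. Hence its value at $v$ is less than $J(v)$.
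\end{proof}

\begin{remark}\label{balanced}
The proof also covers $G_k(\F^{2k})$. Here $b=0$, and the isometry $P\mapsto I-P$ exchanges tubes with complements of tubes, so $J(1-v)=J(v)$. Both $\Lambda$ and $F(0,0)$ equal $a(1-\xi^2)/4$. Let $v_*=1-\Phi(1)=0.1586\ldots$ and let $k$ be large. For $v_*+\varepsilon\leq v\leq1/2$, \eqref{Lambda} holds, and the isoperimetric regions are exactly the tubes and the complements of tubes. For $\varepsilon\leq v\leq v_*-\varepsilon$, the argument for (iii) shows that these are not isoperimetric.
\end{remark}

\begin{remark}
Some lower bound on $v$ is necessary, since in a fixed closed manifold the isoperimetric regions of very small volume are nearly round balls \cite{MJ}. We have not estimated $N$, and we do not identify the solutions in the cases where tubes fail. The method needs large rank, so it does not settle Berger's conjecture for the projective spaces.
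\end{remark}

\end{document}
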